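\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\Gf}{\mathfrak G_{\rm fin}}
\newcommand{\Gi}{\mathfrak G_{\infty}}
\newcommand{\Ai}{{\rm Ai}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\uX}{\underline X}
\newcommand{\uG}{\underline G}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Entire Functions and Relaxation of Dyson's Model\\
to the Airy$_\beta$ Line Ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dyson's model is a system of Brownian particles on $\R$ which repel
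each other by a force inversely proportional to their distance.
For $\beta=2$, Katori and Tanemura proved that the infinite system started
from the zeros of the Airy function relaxes to the stationary Airy dynamics.
We treat every $\beta>0$ and every infinite configuration
$x_1\ge x_2\ge\cdots$ with $\sum_j(1+x_j^2)^{-1}<\infty$.
We construct the dynamics as a strong limit of finite systems, and show that
after an explicit centering and scaling it always relaxes to the
Airy$_\beta$ line ensemble.
The initial datum is an entire function $f$ with zeros $x_j$.
In the frame of Katori and Tanemura, where no scaling is made,
relaxation takes place if and only if $f''(z)/f(z)-z\to0$ as $z\to+\infty$.
The relaxation is derived from a criterion for finite systems with arbitrary
initial configurations and observation times:
the Airy$_\beta$ line ensemble appears at the right edge
if and only if an explicit effective number of particles tends to infinity.
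\end{abstract}

\section{Introduction}

\subsection{Dyson's model and the relaxation problem at the soft edge}

Fix $\beta>0$. Dyson's model \cite{Dys62} with $N$ particles and a constant
drift $b\in\R$ is the system $X_1(t)\ge\dots\ge X_N(t)$ solving
\begin{equation}
dX_j(t)=\sqrt{2/\beta}\,dB_j(t)+
\Big\{b+\sum_{k\ne j}\frac1{X_j(t)-X_k(t)}\Big\}dt,
\qquad X_j(0)=x_j,
\label{eq:Dyson}
\end{equation}
where $B_1,B_2,\dots$ are independent standard Brownian motions.
For every $\beta>0$ and $x_1\ge\dots\ge x_N$ there is a unique strong
solution, and each term of the drift is locally integrable in time \cite{CL97}.
Collisions occur when $\beta<1$, but only on a Lebesgue null set of times.

Let $0>a_1>a_2>\cdots$ be the zeros of the Airy function.
Katori and Tanemura \cite{KT09} took $\beta=2$, $x_j=a_j$ and
$b=\Ai'(0)/\Ai(0)+\sum_{j\le N}1/a_j$, and studied
\begin{equation}
Y_j(t)=X_j(t)+t^2/4 .
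\label{eq:Y}
\end{equation}
Their main theorem says that this system has a limit as $N\to\infty$, and
that in the long run the limit converges, in finite dimensional distributions,
to the stationary process with the extended Airy kernel.
The proof uses the completeness of the functions $\Ai(\cdot+a_j)$ on the half
line, and is therefore tied to one configuration and to $\beta=2$.
They expected the stationary state to attract other configurations as well.

The stationary process is now available for all $\beta>0$.
It is the {\it Airy$_\beta$ line ensemble}, constructed by Landon \cite{Lan20}
for $\beta\ge1$ and by Gorin, Xu and Zhang \cite{GXZ24} in general.
The work closest to ours is that of Huang and Zhang \cite{HZ24}, who
characterized it by a stochastic equation for its Stieltjes transform.
They point out that their proof also gives relaxation for this equation.
Their hypothesis, called Airy-like, is that the transform equals
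$\sqrt z$ up to a power-saving error in a complex domain.
Infinite systems at the soft edge were constructed for $\beta=1,2,4$ by
Osada and Tanemura \cite{OT14}.
Recently Assiotis and Li \cite{AL26} constructed the $\beta=2$ dynamics from
any Laguerre--P\'olya function, and proved relaxation to the sine process
from symmetric configurations with power-law growth. For $\beta\ge1$ they
extended the construction of Tsai \cite{Tsa16}, which concerns configurations
of constant asymptotic density.

For finite systems, edge universality and rigidity were obtained under
regularity or lower mass conditions on the initial data in
\cite{LY17,AdH20,AgH24}; see also \cite{NV22} for $\beta=2$, and \cite{HX26}
for the location of the support with arbitrary data.
Huang, Xu and Xu \cite{HXX26} proved convergence to the Airy$_\beta$ line
ensemble for all $\beta>0$, at macroscopic times at which the limiting
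density has a regular square-root edge. They also treat potentials and
discrete models, which we do not consider.

Which infinite configurations relax to the Airy$_\beta$ line ensemble?
What is its basin of attraction in the frame (\ref{eq:Y})?
For which finite configurations and times does it appear?
We answer these questions for all $\beta>0$ and all systems that have a
rightmost particle.

\subsection{Entire functions and the effective number of particles}

As in \cite{KT09,AL26}, the configuration and the drift are recorded together
in an entire function. For (\ref{eq:Dyson}) it is
$f(z)=e^{bz}\prod_j(z-x_j)$, and for infinite systems it is a canonical
product of genus at most one, multiplied by an exponential.
Given a time $T>0$, let $\zeta>x_1$ solve $\sum_j(\zeta-x_j)^{-2}=1/T$.
This is the point that determines the edge of a free convolution with a
semicircle law \cite{Bia97}. We call
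\begin{equation}
\Lambda^3=\sum_j\Big(\frac{\zeta-x_1}{\zeta-x_j}\Big)^3
\label{eq:Neff}
\end{equation}
the {\it effective number of particles}.
It equals $N$ if all particles start at one point.
We prove that $\Lambda\to\infty$ is necessary and sufficient for the
Airy$_\beta$ line ensemble to appear at the edge
(Theorem \ref{thm:finite}). Thus it plays the role of Lindeberg's condition
in the central limit theorem. No limiting density is assumed, and $\Lambda$
may diverge arbitrarily slowly.

For an infinite configuration, $\zeta\to\infty$ as $T\to\infty$, and each
term of (\ref{eq:Neff}) tends to one. The condition then holds automatically,
so that {\it every} infinite system relaxes after rescaling.
Comparing the centering and the scale with those of (\ref{eq:Y}), we find
that the basin of attraction consists exactly of the functions $f$ that solve
Airy's equation asymptotically, $f''(z)/f(z)-z\to0$ as $z\to+\infty$
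(Theorem \ref{thm:main}).

We use three tools from earlier work: the characterization of \cite{HZ24},
the method of characteristics \cite{HL19,AdH20,AgH24,HXX26}, and the
comparison of gaps \cite{Tsa16,AL26}. The scheme of proving tightness and
then verifying the characterization is that of \cite{HZ24,HXX26}.
The hypotheses on the initial data are removed by Lemma \ref{lem:line}.
Along a real characteristic the sums $\sum_j(z-X_j)^{-k}$ with $k=2,3$ obey
equations whose error terms are controlled by the sum with $k=3$ alone.
This gives estimates whose constants depend only on $\beta$.

Section 2 contains the definitions, the results and some remarks.
Section 3 collects estimates for finite systems, and the theorems are proved
in Section 4.

\section{Preliminaries and Main Results}

The letters $C,c$ denote positive constants depending only on $\beta$, and
$A\asymp B$ means $cB\le A\le CB$.
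We write $\HH$ for the upper half plane and $\cO$ for the space of holomorphic
functions on $\HH$ with locally uniform convergence.
Square roots are principal, and $c_\beta=1/\beta-1/2$.

\subsection{Logarithmic derivatives of entire functions}

We say that $G$ is of {\it particle type} if
\begin{equation}
G(z)=b_0-\gamma z+\sum_j\Big\{\frac1{z-x_j}+\frac{x_j}{1+x_j^2}\Big\},
\qquad \sum_j\frac1{1+x_j^2}<\infty,
\label{eq:type}
\end{equation}
with $b_0\in\R$, $\gamma\ge0$ and a finite or countable family of real $x_j$,
repetitions being allowed.
Let $\Gi$ be the set of such functions with $\gamma=0$ and infinitely many
poles $x_1\ge x_2\ge\cdots$.
Let $\Gf$ be the set of functions $b+\sum_{j=1}^N(z-x_j)^{-1}$ with
$x_1\ge\dots\ge x_N$, $N\ge1$.
In both cases $G=f'/f$ for an entire function $f$ with zeros $x_j$.
We put $S_k(z)=\sum_j(z-x_j)^{-k}$ for $k\ge2$.

Let $d(z)$ be the distance from $z$ to the poles.
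Every $G$ of particle type satisfies
\begin{equation}
|G'(z)|\le\frac{|\Im G(z)|}{\Im z}\quad(z\in\HH),\qquad
|G(z)|\le C|G(\ii)|(1+|z|)^2\Big(1+\frac1{d(z)}\Big).
\label{eq:nev}
\end{equation}
If $G\in\Gf\cup\Gi$ and $z>x_1$, then
\begin{equation}
|G(\ii)|\le|G(z)|+(2+|z|)^2S_2(z),\qquad
S_3(z)^{-1/3}\le z-x_1\le\frac{S_2(z)}{S_3(z)}.
\label{eq:real}
\end{equation}
These follow from the definitions and the identity
$G(z)-G(w)=(w-z)\{\gamma+\sum_j(z-x_j)^{-1}(w-x_j)^{-1}\}$.
Convergence of Nevanlinna functions implies vague convergence of their
representing measures. Hence a limit in $\cO$ of functions of particle type
is of particle type, and the poles converge vaguely. If the poles are
uniformly bounded above, then the $j$-th largest pole converges in
$[-\infty,\infty)$, and by (\ref{eq:nev}) the functions converge locally
uniformly to the right of the largest limiting pole.

For $G\in\Gf\cup\Gi$ and $T>0$, define $\zeta_T>x_1$ by $S_2(\zeta_T)=1/T$,
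and put
\begin{equation}
\begin{gathered}
v_T=G(\zeta_T),\qquad E_T=\zeta_T+Tv_T=\min_{z>x_1}\{z+TG(z)\},\\
\sigma_T=T\,S_3(\zeta_T)^{1/3},\qquad
\Lambda_T=(\zeta_T-x_1)\,S_3(\zeta_T)^{1/3}.
\end{gathered}
\label{eq:param}
\end{equation}
The last definition agrees with (\ref{eq:Neff}). Differentiation in $T$ gives
\begin{equation}
E_T'=v_T,\qquad E_T''=-\frac1{2\sigma_T^3}.
\label{eq:Eder}
\end{equation}

An element of $\Gf$ specifies the drift and the initial configuration in
(\ref{eq:Dyson}); we call it the {\it datum} of the system. We write
$G_t(z)=b+\sum_j(z-X_j(t))^{-1}$ and $S_k(t,z)=\sum_j(z-X_j(t))^{-k}$.
By It\^o's formula,
\begin{equation}
dG_t(z)=\sqrt{2/\beta}\sum_j\frac{dB_j(t)}{(z-X_j(t))^2}
+\{c_\beta G_t''(z)-G_t(z)G_t'(z)\}\,dt .
\label{eq:Ito}
\end{equation}
The process $\sigma_T^{-1}\{X_j(\sigma_T^2t)-\zeta_T-v_T\sigma_T^2t\}$ is again
of the form (\ref{eq:Dyson}). Passing to it, and renaming $T/\sigma_T^2$ as
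$T$, will be called {\it normalizing at $T$}. This leaves $\Lambda_T$
unchanged and makes $\zeta_T=v_T=E_T=0$ and $\sigma_T=1$.
For a normalized datum the numbers $\omega_j=-T/x_j>0$ satisfy
\begin{equation}
\sum_j\omega_j^2=T,\quad\sum_j\omega_j^3=1,\quad\omega_1=\frac1{\Lambda_T},
\quad
T\{G(Th)+h\}=h^2\sum_j\frac{\omega_j^3}{1+h\omega_j}.
\label{eq:omega}
\end{equation}
In particular, in the original units,
\begin{equation}
T/\sigma_T^2\ge\Lambda_T\ge1 .
\label{eq:TL}
\end{equation}

\subsection{The Airy$_\beta$ line ensemble}

Let $\cA=(\cA_j(s))_{j\ge1,s\in\R}$ be the Airy$_\beta$ line ensemble in the
normalization of \cite{HZ24}. It is a stationary family of ordered continuous
curves. The variable $\cA_1(0)$ has the Tracy--Widom$_\beta$ law \cite{RRV11},
which is nondegenerate. For $\beta=2$, $\cA$ is the stationary process
of \cite{KT09}.
Convergence to $\cA$, written $\Rightarrow\cA$, means convergence in law of the
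first $k$ curves in $C([-A,A],\R^k)$ for all $k$ and $A$.
We use the following result.

\begin{thm}[Huang and Zhang {\cite[Theorem 1.15]{HZ24}}]\label{thm:HZ}
Let $(m_s)_{s\in\R}$ be a continuous $\cO$-valued process such that each
$-m_s$ is of particle type. Assume the following.

\smallskip\noindent
{\rm({\bf H.1})} There are $\mathfrak d>0$, times $s_k\to-\infty$ and a tight
family of positive random variables $C_k$ such that all poles of $m_{s_k}$
are at most $C_k$, and
$$
|m_{s_k}(w)-\sqrt w|\le\frac{C_k(\Im\sqrt w)^{1-\mathfrak d}}{\Im w}
\qquad\text{whenever}\quad \Im w\ge C_k\sqrt{1+(\Re w)_+}.
$$
{\rm({\bf H.2})} For $w\in\C\setminus\R$,
$dm_s(w)=dM_s(w)+\{c_\beta m_s''(w)+m_s(w)m_s'(w)-\frac12\}ds$,
where the $M(w)$ are continuous martingales in a common filtration and
$$
d\langle M(w),M(w')\rangle_s
=\frac2\beta\,\partial_w\partial_{w'}\frac{m_s(w)-m_s(w')}{w-w'}\,ds ,
$$
the right side being extended continuously to $w=w'$.

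\smallskip\noindent
Then the poles of $m_s$, in decreasing order, form a line ensemble with the
law of $\cA$.
\end{thm}

\subsection{Statement of results}

For a system $X$ with datum $G$ and for $T>0$, put
\begin{equation}
\cX_j^T(s)=\frac{X_j(T+\sigma_T^2s)-E_T-v_T\sigma_T^2s}{\sigma_T}+\frac{s^2}4,
\qquad s\ge-T/\sigma_T^2 .
\label{eq:scaled}
\end{equation}
In all the statements $\beta>0$ is arbitrary and fixed.

\begin{thm}\label{thm:finite}
Let $G^n\in\Gf$ and $T_n>0$ be arbitrary. Denote by $\Lambda_n,\sigma_n,\cX^n$
the objects {\rm(\ref{eq:param})} and {\rm(\ref{eq:scaled})} for $G^n$ at
time $T_n$. The following are equivalent.

\smallskip\noindent
{\rm(a)} $\Lambda_n\to\infty$.

\noindent
{\rm(b)} $T_n/\sigma_n^2\to\infty$ and $\cX^n\Rightarrow\cA$.

\noindent
{\rm(c)} There are deterministic $\hat E_n,\hat v_n$ and $\hat\sigma_n>0$ with
$T_n/\hat\sigma_n^2\to\infty$ such that the processes {\rm(\ref{eq:scaled})}
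formed with these constants converge to $\cA$.
\end{thm}

We say that $G^n\in\Gf$ {\it approximates} $G\in\Gi$ if $G^n\to G$ in $\cO$ and
the poles of the $G^n$ are uniformly bounded above. An example is given by the
truncations $G^{[N]}$, obtained by keeping the terms $j\le N$
in (\ref{eq:type}).

\begin{thm}\label{thm:infinite}
For every $G\in\Gi$ there is a continuous process $X=(X_j(t))_{j\ge1,t\ge0}$,
adapted to $(B_j)$, with the following property.
If $G^n$ approximates $G$, and $X^n$ solves {\rm(\ref{eq:Dyson})} with datum
$G^n$ and Brownian motions $(B_j)$, then for all $j$ and $t_0$,
$$
\sup_{t\le t_0}|X_j^n(t)-X_j(t)|\to0\quad\text{in probability.}
$$
\end{thm}

We call $X$ Dyson's model with datum $G$. Our main theorem describes its
long-time behavior.

\begin{thm}\label{thm:main}
Let $G=f'/f\in\Gi$ and let $X$ be Dyson's model with datum $G$.

\smallskip\noindent
{\rm(i)} As $T\to\infty$, we have $T/\sigma_T^2\to\infty$ and
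$\cX^T\Rightarrow\cA$.

\smallskip\noindent
{\rm(ii)} Put $Y_j(t)=X_j(t)+t^2/4$. The following are equivalent.

{\rm(a)} $Y(T+\cdot)\Rightarrow\cA$ as $T\to\infty$.

{\rm(b)} $Y_1(T)$ converges in law to the Tracy--Widom$_\beta$ distribution.

{\rm(c)} $f''(z)/f(z)-z\to0$ as $z\to+\infty$ along the real axis.
\end{thm}

\subsection{Remarks on the scope of the results}

(1) For a configuration bounded above, the finite systems of \cite{KT09} have
the data $\Ai'(0)/\Ai(0)+\sum_{j\le N}\{1/a_j+1/(z-x_j)\}$.
Under conditions (C.1) and (C.2) of that paper they approximate an element of
$\Gi$. So for $\beta=2$ our $Y$ is the process constructed there.
For $x_j=a_j$ we have $f=\Ai$, and (c) holds because $f''=zf$.
This recovers the main theorem of \cite{KT09}, now for all $\beta$ and
with convergence of paths.

\medskip\noindent
(2) Condition (c) involves only the real axis and requires no rate.
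Suppose, for example, that $n(r)=\#\{j:x_j\ge-r\}$ equals
$\frac2{3\pi}r^{3/2}+o(r^{1/2})$. Then
$S_2(z)=2\int n(r)(z+r)^{-3}dr=\frac12z^{-1/2}+o(z^{-3/2})$, so that
$G(z)=\text{const}-\sqrt z+o(z^{-1/2})$. Hence (c) holds for exactly one
value of $b_0$.
Part (i) does not require Airy-type growth at all.
If $x_j\sim-j^{1/p}$ with $0<p<2$, then $\sigma_T$ is of order
$T^{(3-2p)/(6-3p)}$. This is $T^{1/3}$ for the negative integers, and it is of
order one only for $p=3/2$.

\medskip\noindent
(3) The summability in (\ref{eq:type}) cannot be weakened.
Suppose that $x_1\ge x_2\ge\cdots$ and $\sum_j(1+x_j^2)^{-1}=\infty$.
Start (\ref{eq:Dyson}) from the first $N$ points with any drift, and fix $T$.
As $N\to\infty$ we have $\zeta_T\to\infty$. Therefore $\Lambda_T\to\infty$ and
$\sigma_T^3\le T^2/(\zeta_T-x_1)\to0$. By Theorem \ref{thm:finite},
$X_1(T)-X_k(T)\to0$ in probability for every $k$, so the labelled particles
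have no locally finite limit.

\medskip\noindent
(4) We do not treat configurations unbounded on both sides, for which the
$\beta=2$ dynamics is constructed in \cite{KT09,AL26}.
We also give no rate of convergence.

\section{Properties of the Finite Systems}

We shall use the exponential inequality
$\PP(\sup\mathcal M\ge x,\ \langle\mathcal M\rangle_\infty\le y)
\le e^{-x^2/2y}$ for continuous local martingales $\mathcal M$ started at zero.

\subsection{Characteristic lines}

\begin{lem}\label{lem:line}
Let $G\in\Gf$, $0<t_1<T$ and $0<\delta\le1/10$. Put
$\ell_T(t)=\zeta_T+v_Tt$ and suppose that
$$
\tau:=\frac{\sigma_T^2\,t_1}{T(T-t_1)}\le1 .
$$
With probability at least $1-Ce^{-c\delta^2/\tau}$, for all $t\in[0,t_1]$ we
have $X_1(t)<\ell_T(t)$ and
$$
|G_t(\ell_T(t))-v_T|\le\frac{C\delta\sigma_T}{T-t},\qquad
S_2(t,\ell_T(t))\asymp\frac1{T-t},\qquad
S_3(t,\ell_T(t))\asymp\frac{\sigma_T^3}{(T-t)^3}.
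$$
\end{lem}

\begin{proof}
Normalize at $T$, so that $\ell_T\equiv0$, and write $u=T-t$. Then
$\tau=\int_0^{t_1}u^{-2}dt$. By (\ref{eq:TL}), $1/u\le1/T+\tau\le2$ on
$[0,t_1]$.

Let $Z$ solve $\dot Z=G_t(Z)$, $Z(0)=0$, as long as $Z>X_1$. Put
$\alpha_j=1/(Z-X_j)$, $g=G_t(Z)$, $p_k=\sum_j\alpha_j^k$ and
$\kappa=\sqrt{2/\beta}$. From (\ref{eq:Ito}) and its first two derivatives
in $z$,
\begin{align*}
dg&=\kappa\sum_j\alpha_j^2\,dB_j+2c_\beta p_3\,dt,\\
dp_2&=2\kappa\sum_j\alpha_j^3\,dB_j+(p_2^2+6c_\beta p_4)\,dt,\\
dp_3&=3\kappa\sum_j\alpha_j^4\,dB_j+(3p_2p_3+12c_\beta p_5)\,dt .
\end{align*}
The three processes
$$
W=Z+ug,\qquad V=1/p_2-u,\qquad U=\log(p_3/p_2^3)
$$
start at zero. Stop at $t_1$, or earlier when one of them reaches $\pm\delta$.
Up to this time $0.8u\le1/p_2\le1.2u$ and $cu^{-3}\le p_3\le(1.3/u)^3$.
Consequently
\begin{equation}
Z-X_1\ge u/1.3\ge0.38,\qquad p_k\le p_3^{k/3}\le(1.3/u)^k\quad(k\ge3).
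\label{eq:close}
\end{equation}
Moreover $(Z/u)^{\textstyle\cdot}=W/u^2$, which gives $|Z|\le\delta$ and
$|g|=|W-Z|/u\le2\delta/u$. In particular $Z$ is defined up to the stopping
time.

We have $dW=u\,dg$, and the terms $p_2^2$ and $3p_2p_3$ cancel in $dV$ and
$dU$. By It\^o's formula, the drifts and the quadratic variations per unit
time are bounded by $C$ times the following quantities:
$$
\begin{array}{c|c|c}
&\text{drift}&\text{quadratic variation}\\ \hline
W&up_3&u^2p_4\\
V&p_4/p_2^2+p_6/p_2^3&p_6/p_2^4\\
U&p_5/p_3+p_4/p_2+p_8/p_3^2+p_6/p_2^2&p_8/p_3^2+p_6/p_2^2
\end{array}
$$
By (\ref{eq:close}) and $u\ge1/2$, every entry is at most $Cu^{-2}$. So each
stopped process has total drift and total quadratic variation at most
$C_1\tau$, where $C_1=C_1(\beta)$. If $\delta\ge2C_1\tau$, the probability that
one of them reaches $\pm\delta$ is at most $6e^{-\delta^2/(8C_1\tau)}$.
Otherwise $\delta^2/\tau\le C_1$, and the lemma is trivial for large $C$.

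On the remaining event $|Z|\le\delta\le(Z-X_1)/3$ throughout $[0,t_1]$.
Hence $X_1<0$ and $-X_j\asymp Z-X_j$ for all $j$. This gives
$S_k(t,0)\asymp p_k$ for $k=2,3$, and
$|G_t(0)|\le|g|+C\delta p_2\le C\delta/u$.
\end{proof}

Applying the lemma to a line aimed at a later time, we see that $\sigma_T$ is
always the relevant scale.

\begin{lem}\label{lem:tight}
For each $\varepsilon>0$ there is an integer $K=K(\beta,\varepsilon)$ such that,
for all $G\in\Gf$ and $T>0$, with probability at least $1-\varepsilon$,
$$
|X_1(T)-E_T|\le K\sigma_T,\qquad X_1(T)-X_K(T)\ge\sigma_T .
$$
Here $X_K=-\infty$ if $K>N$.
\end{lem}

\begin{proof}
Normalize at $T$, let $h\ge1$, and define $T'>T$ by $\zeta_{T'}=Th$. Put
$$
\omega_j'=\frac{\omega_j}{1+h\omega_j},\qquad
\mu=\sum_j(\omega_j^2-\omega_j'^2),\qquad \nu=\sum_j\omega_j'^3 .
$$
Then $T'=T^2/(T-\mu)$, $T'-T=\mu T'/T$ and $\sigma_{T'}=\nu^{1/3}T'/T$.
Since $\omega_j\le1$ and $\sum_j\omega_j^3=1$, we have
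$(1+h)^{-3}\le\nu\le1$. For $0\le\omega\le1$,
$$
\tfrac34\omega\le1-(1+h\omega)^{-2}\le2h\omega,\qquad
(1+h\omega)^2-1\ge2h\omega,
$$
and so $\max(3/4,2h\nu)\le\mu\le2h$.

Apply Lemma \ref{lem:line} with $T'$ in place of $T$, with $t_1=T$ and
$\delta=1/10$. Here $\tau=\nu^{2/3}/\mu\le(2h)^{-2/3}\mu^{-1/3}\le h^{-2/3}$.
By (\ref{eq:omega}), the point $z=\ell_{T'}(T)$ lies in $[0,h^2]$.
With probability at least $1-Ce^{-ch^{2/3}}$ we get $X_1(T)<z$,
$S_2(T,z)\le C$ and $S_3(T,z)\asymp\nu/\mu^3$, whence
$ch^{-6}\le S_3(T,z)\le C$. Then (\ref{eq:real}) gives $z-X_1(T)\le Ch^6$.
The number of particles in $[X_1(T)-1,X_1(T)]$ is at most
$(z-X_1(T)+1)^3S_3(T,z)\le Ch^{18}$. Choose $h$ large and then $K$.
\end{proof}

\subsection{Comparison}

Part (ii) below is the comparison of gaps used in \cite{Tsa16,AL26}.
We include a proof that allows collisions.

\begin{lem}\label{lem:comp}
Let $X$ and $\uX$ be finite systems driven by the same Brownian motions,
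and let $\uX$ have $N$ particles.

\noindent
{\rm(i)} If they have the same number of particles and the same drift, then
$\sum_j(X_j-\uX_j)^2$ is nonincreasing.

\noindent
{\rm(ii)} If $\uX$ starts from the first $N$ points of $X(0)$, with any drift,
then $X_j-X_{j+1}\le\uX_j-\uX_{j+1}$ for all $j<N$ and all times.
\end{lem}

\begin{proof}
The differences $X_j-\uX_j$ are absolutely continuous, and all gaps are
positive at almost every time. Part (i) holds because the interaction is the
gradient of the concave function $\sum_{j<k}\log(x_j-x_k)$.

For (ii), the gap $y_j=x_j-x_{j+1}$ of an $N$-particle system has drift
$$
\phi_j(y)=\frac2{y_j}-\sum_{k\ne j,j+1}\frac{y_j}{(x_j-x_k)(x_{j+1}-x_k)} .
$$
This is nondecreasing in every other gap. The sum
$\sum_j\phi_j=\sum_{k>1}(x_1-x_k)^{-1}+\sum_{k<N}(x_k-x_N)^{-1}$ is
nonincreasing in every gap. Further particles on the left only decrease the
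drifts. Let $y,\underline y$ be the first $N-1$ gaps of $X,\uX$, and let
$\bar y$ be their coordinatewise maximum. At almost every time,
$$
\frac d{dt}\sum_{j<N}(y_j-\underline y_j)_+
\le\sum_{j:\,y_j>\underline y_j}\{\phi_j(y)-\phi_j(\underline y)\}
\le\sum_{j<N}\{\phi_j(\bar y)-\phi_j(\underline y)\}\le0 .
$$
The sum of the positive parts vanishes at time zero, and (ii) follows.
\end{proof}

\subsection{Compactness}

\begin{lem}\label{lem:compact}
Let $X^n$ be finite systems on a compact time interval $I$, and suppose that
the variables $\sup_{t\in I}\{(X_1^n(t))_++|G_t^n(\ii)|\}$ are tight.
Then $(G_t^n)$ is tight in $C(I,\cO)$. Every limit $(G_t)$ is of particle type
at all times, with poles $X_1(t)\ge X_2(t)\ge\cdots$ bounded above.
If almost surely it has infinitely many poles at all times, then the $X_j$ are
continuous, and along the same subsequence $X_j^n\to X_j$ in law in $C(I)$,
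jointly in $j$ and with $G^n$.
\end{lem}

\begin{proof}
Stop when $|G_t^n(\ii)|$ exceeds a large constant. By (\ref{eq:nev}) and
Cauchy's estimates, the functions $G^n_t$, and the drift and quadratic
variation per unit time in (\ref{eq:Ito}), are then bounded locally uniformly
in $z\in\HH$ and uniformly in $n$. So $G^n(z)$ is tight in $C(I)$ for each $z$,
and equicontinuity in $z$ gives tightness in $C(I,\cO)$.

By Skorokhod's theorem, along a further subsequence we may assume that $G^n$
and $\sup_I(X_1^n)_+$ converge almost surely. If $t_n\to t$, then
$G_{t_n}^n\to G_t$. By Sect.~2.1, $G_t$ is of particle type and
$X_j^n(t_n)\to X_j(t)$ in $[-\infty,\infty)$. When these limits are finite,
this implies that $X_j$ is continuous and that the convergence is uniform.
\end{proof}

\section{Proof of Results}

\subsection{Proof of Theorem \ref{thm:finite}}

It is clear that (b) implies (c).

\medskip\noindent{\bf Proof that (a) implies (b).}
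The first assertion in (b) follows from (\ref{eq:TL}).

\smallskip\noindent{\it Step 1. A form of the hypothesis that is stable under
time shifts.}
Normalize at $T_n$ and shift time, so that the $n$-th system starts at time
$s=-T_n$. We must prove that $X_j^n(s)+s^2/4$ converges to $\cA$.
By (\ref{eq:omega}), the initial datum satisfies
\begin{equation}
T_n\to\infty,\qquad x_1^n/T_n\to-\infty,\qquad
T_n\{G^n_{-T_n}(T_nh)+h\}\to h^2
\label{eq:star}
\end{equation}
locally uniformly in $h\in\C$. Only (\ref{eq:star}) will be used from now on.

For $\theta\in\R$ define the {\it $\theta$-shifted system}
$\tilde X_j(s)=X_j^n(s+\theta)+\theta s/2+\theta^2/4$.
It is of the form (\ref{eq:Dyson}), it starts at time
$-\tilde T=-T_n-\theta$, and
\begin{equation}
\tilde G_s(z)=G_{s+\theta}^n(z-\theta s/2-\theta^2/4)+\theta/2 .
\label{eq:shift}
\end{equation}
Thus $\tilde G_{-\tilde T}(\tilde Th)=G_{-T_n}^n(T_nh')+\theta/2$ with
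$h'=h+\theta/2+(\theta h+\theta^2/4)/T_n$. Since
$(h+\theta/2)^2-\theta h-\theta^2/4=h^2$, the shifted systems also satisfy
(\ref{eq:star}).

Differentiating (\ref{eq:star}) at $h=0$, we find for the initial datum
$$
G^n_{-T_n}(0)=o(1/T_n),\qquad 1/S_2(0)=T_n+o(1),\qquad T_n^3S_3(0)\to1 .
$$
Fix $u\ge2$. Apply Lemma \ref{lem:line} to the line $\ell$ which starts from
the point $0$, up to time $s=-u$ and with $\delta=1/10$.
For large $n$ we have $\tau\le2/u$. We obtain an event $\Omega_n(u)$ of
probability at least $1-Ce^{-cu}$ on which, for $-T_n\le s\le-u$,
\begin{equation}
\begin{gathered}
X_1^n(s)<\ell(s),\qquad|\ell(s)|\le1,\qquad|G_s^n(\ell(s))|\le C,\\
S_2(s,\ell(s))\le C/|s|,\qquad S_3(s,\ell(s))\le C/|s|^3 .
\end{gathered}
\label{eq:Omega}
\end{equation}

\smallskip\noindent{\it Step 2. Tightness and {\rm({\bf H.2})}.}
Let $A\ge0$, and apply (\ref{eq:Omega}) to the system shifted by $\theta=A+u$.
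By (\ref{eq:shift}) and (\ref{eq:real}), for large $n$,
\begin{equation}
\PP\Big(\sup_{|s|\le A}\{(X_1^n(s))_++|G_s^n(\ii)|\}>C(A+u)^4\Big)
\le Ce^{-cu}.
\label{eq:tail}
\end{equation}
By Lemma \ref{lem:compact}, every subsequence has a further subsequence along
which $G^n$ converges in law in $C(\R,\cO)$. Fix such a limit $(G_s)$.
It also satisfies (\ref{eq:tail}). Put
$$
m_s(w)=-G_s(w-s^2/4)-s/2,
$$
and define $m_s^n$ from $G_s^n$ in the same way. The poles of $m_s^n$ are
$X_j^n(s)+s^2/4$.

By (\ref{eq:Ito}), $m^n$ satisfies the equations in ({\bf H.2}) exactly.
The drift and the bracket there are continuous functionals of the path
in $C(\R,\cO)$. A limit in law of continuous local martingales, taken jointly
with the process to which they are adapted, is a local martingale
\cite[Chapter IX, Sect.~1]{JS03}. Apply this to $M(w)$, and to $M(w)M(w')$
minus its bracket. It follows that $m$ satisfies the same equations with local
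martingales. By (\ref{eq:tail}), $\sup_{|s|\le A}|G_s(\ii)|$ has all moments.
By (\ref{eq:nev}), so do the increments of $M$, uniformly on compact time
intervals. Thus they are martingales, and ({\bf H.2}) holds.

\smallskip\noindent{\it Step 3. An estimate at one complex point.}
Let $Q=\{w:\Re w\le0,\ \Im w\ge1\}$. Fix $u\ge2$ and $w\in Q$ with
$|w|\ge L_0$, where $L_0=L_0(\beta,u)$ is large. Put $q=\Im\sqrt w$, so that
$|w|/2\le q^2\le|w|$. For $-T_n\le s\le0$ define
$$
g_n=G_{-T_n}^n(T_n\sqrt w),\qquad z(s)=T_n\sqrt w+(s+T_n)g_n=z(0)+sg_n .
$$
By (\ref{eq:star}), $g_n\to-\sqrt w$ and $z(0)\to w$. Write $q_n=-\Im g_n$ and
$\eta(s)=\Im z(s)=\eta(0)+q_n|s|$. For large $n$,
$$
\Re g_n<0,\qquad q/2\le q_n\le2q,\qquad\eta(0)\ge1/2,\qquad|z(0)|\le3q^2 .
$$
Put
$$
D(s)=G_s^n(z(s))-g_n,\qquad H=\eta D,\qquad
\rho(s)=\eta(s)\sum_j|z(s)-X_j^n(s)|^{-3}.
$$
Then $H(-T_n)=0$, and (\ref{eq:Ito}) gives
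$$
dH=\eta\sqrt{2/\beta}\sum_j\frac{dB_j}{(z-X_j^n)^2}
+\Big\{\Big(-(G_s^n)'(z)-\frac{q_n}\eta\Big)H+c_\beta\eta\,(G_s^n)''(z)\Big\}ds.
$$
We have
\begin{equation}
\max\{|(G_s^n)'(z)|,\rho\}\le\sum_j|z-X_j^n|^{-2}
=\frac{|\Im G_s^n(z)|}\eta\le\frac{q_n+|D|}\eta ,
\label{eq:Ward}
\end{equation}
and also $\eta^2\sum_j|z-X_j^n|^{-4}\le\rho$ and
$\eta|(G^n_s)''(z)|\le2\rho$.
The gradient and the Hessian of $\Psi=(1+|H|^2)^{1/2}$, as a function of
$H\in\R^2$, have norm at most one. Hence there is a real local martingale
$\mathcal M$ with
\begin{equation}
d\Psi\le d\mathcal M+\{|H|^2/\eta^2+C\rho\}\,ds,\qquad
d\langle\mathcal M\rangle\le C\rho\,ds .
\label{eq:Psi}
\end{equation}

Stop at time $0$, or earlier when $|H|$ reaches $q^{1/2}$. Up to this time
$|D|\le2q^{1/2}\le q_n$ and $\int|H|^2\eta^{-2}ds\le q/(q_n\eta(0))\le4$.
We claim that on $\Omega_n(u)$, up to the same time,
\begin{equation}
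\int\rho\,ds\le C\log q .
\label{eq:rho}
\end{equation}
Let $s_0=C_2q^2$ with a large constant $C_2=C_2(\beta)$. We have $s_0\ge u$ if
$L_0$ is large. On $[-s_0,0]$, (\ref{eq:Ward}) gives $\rho\le2q_n/\eta$, whose
integral is $2\log(1+q_ns_0/\eta(0))\le C\log q$.
For $s\le-s_0$, (\ref{eq:Omega}) and (\ref{eq:real}) give
$\ell(s)-X_1^n(s)\ge c|s|\ge2(3q^2+1)$, while
$\Re z(s)\ge-3q^2\ge\ell(s)-(3q^2+1)$. Therefore
$|z-X_j^n|\ge(\ell-X_j^n)/2$ for all $j$, and
$\rho\le8\eta S_3(s,\ell(s))\le Cq/s^2$. The integral of this over $s\le-s_0$
is at most $C$, which proves (\ref{eq:rho}).

If $\Omega_n(u)$ occurs and $|H|$ reaches $q^{1/2}$, then by (\ref{eq:Psi}) and
(\ref{eq:rho}) the stopped $\mathcal M$ reaches $q^{1/2}/2$ and has quadratic
variation at most $C\log q$. Thus, for large $n$,
\begin{equation}
\PP\big(\Omega_n(u)\cap\{|H(0)|\ge|w|^{1/4}\}\big)
\le e^{-cq/\log q}\le e^{-|w|^{1/3}} .
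\label{eq:point}
\end{equation}

\smallskip\noindent{\it Step 4. Verification of {\rm({\bf H.1})}.}
Let $F(w)=G_0(w)+\sqrt w$. Choose a countable set $\mathcal N\subset Q$ that has
$O(R^4)$ points in $\{|w|\le R\}$ and contains a point within $1/|w|$ of each
$w\in Q$. Sum (\ref{eq:point}) over a finite subset of
$\mathcal N\cap\{|w|\ge L_0\}$, let $n\to\infty$, and then let the subset
increase. Outside an event of probability at most
$$
Ce^{-cu}+\sum_{w\in\mathcal N,\,|w|\ge L_0}e^{-|w|^{1/3}},
$$
we obtain $|F(w)|\le|w|^{1/4}/\Im w$ at all points of $\mathcal N$ with
$|w|\ge L_0$. Given $\varepsilon>0$, choose $u$ and then $L_0$ so that this
probability is below $\varepsilon/2$.

At these points $|G_0(w)|\le2|w|^{1/2}$. By (\ref{eq:nev}), the function
$\log|\Im G_0|$ is $1$-Lipschitz on $Q$, and so
$|G_0'(w)|\le C|w|^{1/2}/\Im w$ for $w\in Q$ with $|w|\ge L_0+1$. Hence
\begin{equation}
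|F(w)|\le C|w|^{1/4}/\Im w,\qquad w\in Q,\quad|w|\ge L_0+1 .
\label{eq:left}
\end{equation}
By (\ref{eq:tail}) with $A=0$, there is $L=L(\beta,\varepsilon)\ge L_0+1$ such
that, outside a further event of probability $\varepsilon/2$, all poles of
$G_0$ are at most $L-1$ and $|G_0(\ii)|\le L$.

On $\{\Re w\ge0,\ |w|\ge L\}$ the function $w^{3/4}F(w)$ is holomorphic and has
polynomial growth, by (\ref{eq:nev}). It is bounded on the two rays of the
boundary by (\ref{eq:left}) and reflection, and on the half circle by
(\ref{eq:nev}). The Phragm\'en--Lindel\"of principle gives
$|F(w)|\le L'|w|^{-3/4}$ on this set, with $L'=L'(\beta,\varepsilon)$.
Now for $w\in\HH$,
$$
\frac{(\Im\sqrt w)^{1/2}}{\Im w}\ge\frac12|w|^{-3/4}\quad\text{always},
\qquad
(\Im\sqrt w)^{1/2}\ge(|w|/2)^{1/4}\quad\text{if }\Re w\le0 .
$$
So with probability at least $1-\varepsilon$, the function $m_0=-G_0$ satisfies
the bounds in ({\bf H.1}) with $\mathfrak d=1/2$ and a constant depending only
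on $\beta$ and $\varepsilon$.

By (\ref{eq:shift}), $-m_\theta$ is the limit at time zero of the
$\theta$-shifted systems, and these satisfy (\ref{eq:star}). The same
conclusion therefore holds for each $m_\theta$, with the same constant.
This proves ({\bf H.1}). By Theorem \ref{thm:HZ} the poles of $m$ have the
law of $\cA$, and Lemma \ref{lem:compact} gives $\cX^n\Rightarrow\cA$ along the
subsequence. As the subsequence was arbitrary, (b) follows.

\medskip\noindent{\bf Proof that (c) implies (a).}
Suppose that (c) holds and that $\Lambda_n\le L$ along a subsequence.
Normalize at $T=T_n$; the constants in (c) change accordingly.
Passing to a further subsequence, assume that
$\hat\sigma_n\to\hat\sigma\in[0,\infty]$.
If $\hat\sigma=\infty$, then $X_1^n(T)/\hat\sigma_n\to0$ in probability by
Lemma \ref{lem:tight}, which contradicts the nondegeneracy of $\cA_1(0)$.
If $\hat\sigma=0$, then (c) gives $X_1^n(T)-X_K^n(T)\to0$ in probability for
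every $K$, which contradicts Lemma \ref{lem:tight}.
So $0<\hat\sigma<\infty$ and $T\to\infty$.

Let $t=T-r$ with $0\le r\le T/2$. Since $-LT\le x_1<\zeta_t\le0$,
$$
0\le v_t=\int_{\zeta_t}^0S_2(z)\,dz\le LT/t\le2L .
$$
By (\ref{eq:Eder}), $|E_t|\le2Lr$. Next, Minkowski's inequality in $\ell^{3/2}$
and the bound $\|\cdot\|_{3/2}\le\|\cdot\|_1$ give
$$
S_3(\zeta_t)^{2/3}\le S_3(0)^{2/3}+S_2(\zeta_t)-S_2(0)\le(1+2r)/T^2 ,
$$
so that $\sigma_t^2\le1+2r$.
Apply Lemma \ref{lem:tight} at the times $T$, $T-r$ and $T-2r$.
There is $K'=K'(\beta,L)$ such that, for each fixed $r\ge1$ and all large $n$,
$$
\Delta_n=X_1^n(T-2r)-2X_1^n(T-r)+X_1^n(T)
$$
satisfies $|\Delta_n|\le K'r$ with probability at least $1/2$.
On the other hand, by (c), $\Delta_n$ converges in law to
$$
-\frac{r^2}{2\hat\sigma^3}
+\hat\sigma\big\{\cA_1(-2r/\hat\sigma^2)-2\cA_1(-r/\hat\sigma^2)+\cA_1(0)\big\}.
$$
The term in braces is tight as $r$ varies, by stationarity.
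For large $r$ this is a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:infinite}}

For $G\in\Gi$ we have $\zeta_T\to\infty$ as $T\to\infty$. Each of the
infinitely many terms of (\ref{eq:Neff}) then tends to one, so
\begin{equation}
\Lambda_T\to\infty .
\label{eq:auto}
\end{equation}
Also $G'(z)\to0$ as $z\to+\infty$, so $v_T=o(\zeta_T)$. Fix $t_0>0$.
Then $\ell_T(t)\to\infty$ uniformly in $t\le t_0$.

\begin{lem}\label{lem:limit}
Let $G^n$ approximate $G\in\Gi$. Every subsequence has a further subsequence
along which $(G^n_t,X^n(t))_{t\le t_0}$ converges in law.
For every limit $(G_t,X(t))$, almost surely, $G_t$ belongs to $\Gi$ and has
the poles $X_j(t)$ for all $t\le t_0$.
Moreover, let $T_k\to\infty$ be such that $\Lambda_{T_k}\ge k$, and put
$\ell_k=\ell_{T_k}$. Then almost surely, for large $k$ and uniformly in
$t\le t_0$,
\begin{equation}
G_t(\ell_k(t))=v_{T_k}+o(1/T_k),\qquad -G_t'(\ell_k(t))\asymp1/T_k .
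\label{eq:infty}
\end{equation}
\end{lem}

\begin{proof}
For fixed $T$, the parameters (\ref{eq:param}) of $G^n$ converge to those of
$G$. Take $T$ large, and apply Lemma \ref{lem:line} to $G^n$ with $t_1=t_0$ and
$\delta=(\tau\Lambda_T)^{1/2}$. By (\ref{eq:TL}),
$$
\tau\le\delta^2\le2t_0/T,\qquad\delta\sigma_T\le(2t_0/\Lambda_T)^{1/2},
$$
so the lemma applies, and it fails with probability at most
$Ce^{-c\Lambda_T}$. By (\ref{eq:auto}) and (\ref{eq:real}), the variables
$\sup_{t\le t_0}\{|X_1^n(t)|+|G_t^n(\ii)|\}$ are tight.
By Lemma \ref{lem:comp}(ii), $X_1^n-X_j^n$ is at most the corresponding
difference in the $j$-particle system started from $x_1^n,\dots,x_j^n$.
Hence $\sup_{t\le t_0}|X_j^n(t)|$ is tight for every $j$.
So every limit has infinitely many poles at all times, and
Lemma \ref{lem:compact} gives the joint convergence.

The bound on $S_3$ keeps $X_1^n$ at a positive distance from $\ell_T$,
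uniformly in $n$. The estimates of Lemma \ref{lem:line} on $G_t^n$ and
$(G^n_t)'$ therefore pass to the limit, with the same bound on the probability.
The Borel--Cantelli lemma gives (\ref{eq:infty}). Finally, the coefficient
$\gamma$ of $G_t$ in (\ref{eq:type}) is at most $-G_t'(\ell_k(t))$, so it
is zero.
\end{proof}

\begin{lem}\label{lem:unique}
Let $G^n$ and $\uG^n$ both approximate $G\in\Gi$. Suppose that the poles of
$\uG^n$ are the first $N_n$ poles of $G^n$. If the systems are driven by the
same Brownian motions, then $\sup_{t\le t_0}|X_j^n(t)-\uX_j^n(t)|\to0$ in
probability for every $j$.
\end{lem}

\begin{proof}
Take a joint subsequential limit $(G_t,X,\uG_t,\uX)$ and put
$\Delta_j=X_j-\uX_j$. It suffices to prove $\Delta_j\equiv0$.
Lemma \ref{lem:comp}(ii) gives
\begin{equation}
\Delta_1(t)\le\Delta_2(t)\le\cdots ,
\label{eq:mono}
\end{equation}
and (\ref{eq:infty}) gives, uniformly in $t\le t_0$,
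\begin{equation}
G_t(\ell_k(t))-\uG_t(\ell_k(t))=o(1/T_k).
\label{eq:diff}
\end{equation}

We first show $\Delta_j\le0$. Suppose that $\Delta_J(t)=\varepsilon>0$ for some
$J$ and $t$. Then $\Delta_j(t)\ge\varepsilon$ for all $j\ge J$.
For large real $z$, integrate $\uG_t'-G_t'$ from $z$ to $\ell_k(t)$ and let
$k\to\infty$. By (\ref{eq:diff}) and monotone convergence for the terms
$j\ge J$,
$$
G_t(z)-\uG_t(z)=\sum_j\Big\{\frac1{z-X_j(t)}-\frac1{z-\uX_j(t)}\Big\}
\ge\varepsilon|\uG_t'(z)|-O(z^{-2}).
$$
Since $\uG_t$ has infinitely many poles, $z^2|\uG_t'(z)|\to\infty$.
At $z=\ell_k(t)$ the right side is therefore at least $c\varepsilon/T_k$ for
large $k$, by (\ref{eq:infty}). This contradicts (\ref{eq:diff}).

We next show $\Delta_1\ge0$. For any $y>0$, the drift of the first particle of
a finite system can be written as
$$
G_t^n(X_1^n+y)-\frac1y+\sum_{j\ge2}\Big\{\frac1{d_j}-\frac1{y+d_j}\Big\},
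\qquad d_j=X_1^n-X_j^n .
$$
The summand is positive and decreasing in $d_j$. By Lemma \ref{lem:comp}(ii),
the sum for $X^n$ is at least the sum for $\uX^n$. Take $y=\ell_k(s)$ at time
$s$, with $k$ large, integrate in time, and let $n\to\infty$. We get
$$
\Delta_1(t)\ge\int_0^t
\big\{G_s(X_1(s)+\ell_k(s))-\uG_s(\uX_1(s)+\ell_k(s))\big\}\,ds .
$$
The paths $X_1,\uX_1$ are bounded on $[0,t_0]$. Hence, for large $k$,
(\ref{eq:infty}) shows that deleting them from the arguments changes the
integrand by $O(1/T_k)$. By (\ref{eq:diff}) the integral tends to zero, so
$\Delta_1\ge0$. Together with (\ref{eq:mono}) and $\Delta_j\le0$, this proves
the lemma.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:infinite}.}
Apply Lemma \ref{lem:unique} to $G^{[M_n]}$ and $G^{[N_n]}$ for arbitrary
$M_n\ge N_n\to\infty$. It shows that the systems $X^{[N]}$ with data $G^{[N]}$
form a Cauchy sequence in probability, coordinatewise and locally uniformly in
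time. Let $X$ be the limit, which is continuous and adapted.

Now let $G^n$ be any approximating sequence. Then $x_j^n\to x_j$ for each $j$.
Choose $N_n\to\infty$ so slowly that $\sum_{j\le N_n}|x_j^n-x_j|\to0$.
Let $\uG^n$ have the poles $x_1^n,\dots,x_{N_n}^n$ and the same drift as
$G^{[N_n]}$. It approximates $G$. Then $X^n-\uX^n\to0$ by
Lemma \ref{lem:unique}, and $\uX^n-X^{[N_n]}\to0$ by Lemma \ref{lem:comp}(i).
Hence $X^n\to X$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

(i) The first assertion follows from (\ref{eq:auto}) and (\ref{eq:TL}).
Let $T_n\to\infty$. For fixed $n$, as $N\to\infty$, the parameters of $G^{[N]}$
at time $T_n$ converge to those of $G$, and $X^{[N]}\to X$ by
Theorem \ref{thm:infinite}. We can thus choose $N_n$ with two properties.
First, the value of $\Lambda$ for $G^{[N_n]}$ at $T_n$ is at least
$\Lambda_{T_n}/2$. Second, with probability at least $1-1/n$, the processes
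(\ref{eq:scaled}) for $G^{[N_n]}$ and for $G$ differ by at most $1/n$ for
$j\le n$ and $|s|\le\Lambda_{T_n}/2$.
Theorem \ref{thm:finite}, applied to $G^{[N_n]}$ and $T_n$, now gives
$\cX^{T_n}\Rightarrow\cA$.

\medskip\noindent
(ii) Since $f''/f=G^2-S_2$ and $S_2(z)\to0$, condition (c) is equivalent to
$G(z)^2-z\to0$. Put $e(T)=E_T+T^2/4$. By (\ref{eq:param}) and (\ref{eq:Eder}),
\begin{equation}
e'(T)=v_T+\frac T2,\qquad e''(T)=\frac{1-\sigma_T^{-3}}2,\qquad
G(\zeta_T)^2-\zeta_T=e'(T)^2-e(T).
\label{eq:e}
\end{equation}
By (\ref{eq:scaled}),
\begin{equation}
Y_j(T+s)=\sigma_T\cX_j^T(s/\sigma_T^2)+e(T)+e'(T)s+e''(T)s^2/2 .
\label{eq:YX}
\end{equation}

Clearly (a) implies (b). Assume (b). By (i), (\ref{eq:YX}) at $s=0$ and the
convergence of types theorem, $\sigma_T\to1$ and $e(T)\to0$.
Then $e''(T)\to0$, and Taylor's formula on $[T,T+1]$ gives $e'(T)\to0$.
As $\zeta_T$ runs through $(x_1,\infty)$, the last identity in (\ref{eq:e})
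gives (c).

Assume (c). Since $G$ is decreasing on $(x_1,\infty)$, we have
$G(z)=-\sqrt z+o(z^{-1/2})$. The functions $S_2=-G'$ and $S_3=G''/2$ are
monotone, so the monotone density theorem, applied twice, yields
$$
S_2(z)\sim\tfrac12z^{-1/2},\qquad S_3(z)\sim\tfrac18z^{-3/2}.
$$
Hence $\zeta_T\sim T^2/4$ and $\sigma_T\to1$. From (\ref{eq:param}),
$$
-\frac{T^2}4+o(1)\le\zeta_T-T\sqrt{\zeta_T}+o(1)=E_T
\le\frac{T^2}4+TG\Big(\frac{T^2}4\Big)=-\frac{T^2}4+o(1).
$$
So $e(T)\to0$. By (\ref{eq:e}), $e'(T)\to0$ and $e''(T)\to0$ as well.
Now (a) follows from (i) and (\ref{eq:YX}). \qed

\end{document}
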